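\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{remark}{Remark}
\newtheorem*{notations}{Notations}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\DeclareMathOperator{\Div}{div}
\renewcommand{\labelenumi}{\roman{enumi})}

\title[Breakdown of a hanging viscous layer]{Finite time breakdown of a viscous layer hanging from a ceiling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study a periodic layer of liquid that hangs from a ceiling and moves by the free boundary Stokes equations with gravity. Without surface tension we prove, in every dimension, that the flat layer is the only solution that exists for all times. The lifespan is bounded explicitly by the initial amplitude and the period, and the bound also holds for weak solutions. With surface tension we treat planar layers that are at least two capillary lengths thick. We show that every non-flat solution whose energy does not exceed that of the flat layer has finite lifespan. This includes arbitrarily small perturbations for every Rayleigh--Taylor unstable period.
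\end{abstract}

\maketitle

\section{Introduction}

The instability of a heavy fluid lying above a light one was analyzed by Lord Rayleigh \cite{Ray} and G.~I.~Taylor \cite{Tay}. For a very viscous liquid hanging above air, one neglects inertia and the stresses in the air. Let $d\geq2$ and $\T=\R^{d-1}/\ell\Z^{d-1}$. We write points as $(x,y)\in\T\times(0,\infty)$, where $y$ is the depth below the ceiling $\Sigma=\T\times\{0\}$. The liquid fills a bounded domain $\Omega_t$ between $\Sigma$ and a free surface $\Gamma_t$. With viscosity and specific weight equal to one, the equations are
\begin{equation}\label{flow}
\begin{aligned}
 \Div S&=-e_d, & \Div u&=0 &&\text{in }\Omega_t,\\
 S\nu&=\gamma\vec\kappa, & V&=u\cdot\nu &&\text{on }\Gamma_t.
\end{aligned}
\end{equation}
Here $S=\tau-p\,\mathrm{Id}$ is the stress, $\tau=\nabla u+\nabla u^T$, and $\gamma\geq0$ is the surface tension. The outer normal, mean curvature vector and normal velocity of $\Gamma_t$ are $\nu$, $\vec\kappa$ and $V$. On $\Sigma$ we impose either no slip, $u=0$, or free slip, $u_d=0$ and $\tau_{id}=0$ for $i<d$. The flat layer $\T\times(0,H)$ is stationary. It is linearly unstable exactly if $\ell>2\pi\sqrt\gamma$.

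D.~Canright and S.~Morris \cite{CM} studied the case $\gamma=0$ with free slip in a long-wave approximation. They found that local maxima of the thickness become infinite in finite time, at a rate inversely proportional to the remaining time. Similar predictions for slender pendant drops are due to S.~D.~R.~Wilson \cite{Wil} and to Y.~M.~Stokes, E.~O.~Tuck and L.~W.~Schwartz \cite{STS}. The small slope assumption of \cite{CM} fails before the singular time, so that analysis does not decide whether solutions of \eqref{flow} have finite lifespan. To our knowledge this has remained open.

The rigorous results on the nonlinear instability are of a different kind. J.~Pr\"uss and G.~Simonett \cite{PS}, Y.~Wang and I.~Tice \cite{WT} and T.-T.~Nguyen \cite{Ngu} proved for Navier--Stokes flows that suitable small perturbations leave a fixed neighborhood of the flat state. D.~B\"ohme and B.-V.~Matioc \cite{BM} did so for the two-phase Stokes flow. For an inviscid liquid, T.~Alazard and C.~Zuily \cite{AZ} obtained algebraic growth of the slope from a virial identity. For two planar Stokes fluids of equal viscosity, F.~Gancedo, R.~Granero-Belinch\'on and E.~Salguero \cite{GGS} showed that the interface stays regular for all times. With Z.~Hu and Y.~Yao they proved growth of its length or curvature in infinite time \cite{GGHSY}. Finite time singularities of viscous free surfaces have been constructed for specially prepared data, see for example \cite{CCFGG,CS}.

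We address the following questions for the full system \eqref{flow}:
\begin{itemize}
 \item Does every disturbance of the flat layer have a finite lifespan?
 \item Can the lifespan be estimated from the size of the disturbance?
 \item Can the breakdown be avoided by allowing cusps and self-contact?
 \item What remains true with surface tension?
\end{itemize}
The \emph{mean thickness} $H$ and the \emph{amplitude} $a\geq0$ of a set $\Omega$ are defined by
\[
 H=\frac{|\Omega|}{|\T|},\qquad \frac{a^2}{2}=\frac1{|\T|}\int_\Omega y-\frac{H^2}{2}.
\]
The amplitude vanishes only for the flat layer. If the free surface is a graph $y=H+f(x)$, then $a^2$ is the mean of $f^2$. We write $a_0$ for the amplitude of $\Omega_0$.

\begin{theorem}\label{thmA}
Let $d\geq2$ and $\gamma=0$. If a smooth solution of \eqref{flow} exists on $[0,T)$ and $\Omega_0$ is not flat, then
\[
 T\leq\frac{96}{a_0}+\frac{22\,\ell^2}{a_0^3}.
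\]
The same bound holds for weak solutions in the sense of Definition~\ref{defweak}.
\end{theorem}

We assume no smallness or symmetry, and the surface need not be a graph. The rate predicted in \cite{CM} for the peak thickness appears as an upper bound for the center of mass.

\begin{corollary}\label{corrate}
For a smooth solution as in Theorem~\ref{thmA}, let $\frac H2+z(t)$ be the depth of the center of mass of $\Omega_t$. Then $z(t)\leq\max\{\ell,\,26/(T-t)\}$ for all $t\in[0,T)$.
\end{corollary}

\begin{remark}
We do not determine how a smooth solution first degenerates. The surface may become unbounded, lose regularity, or touch itself or the ceiling. Weak solutions, however, are only required to be measurable sets. So no continuation through such events keeps the force balance, the energy inequality and a finite potential energy beyond the stated time.
\end{remark}

For $\gamma>0$ there are non-flat equilibria, and a condition on the energy $\gamma|\Gamma|-\int_\Omega y$ is needed.

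\begin{theorem}\label{thmB}
Let $d=2$ and $\gamma>0$. Consider a smooth solution of \eqref{flow} on $[0,T)$ whose initial surface is a connected curve of length $L_0$. Then $T<\infty$ in each of the following cases:
\begin{enumerate}
 \item $H\geq2\sqrt\gamma$, $\Omega_0$ is not flat, and $2\gamma(L_0-\ell)\leq\ell a_0^2$.
 \item $H$ is arbitrary and $2\gamma(L_0+\ell)<\ell a_0^2$.
\end{enumerate}
\end{theorem}

The last inequality in i) says that the energy of $\Omega_0$ is at most that of the flat layer. This threshold is sharp, see Example Four. We do not claim that the bound on $H$ is optimal, and we do not treat $\gamma>0$ for $d\geq3$.

Section~\ref{sec2} contains the proof of Theorem~\ref{thmA}. The weight below a horizontal plane is carried by the wet part of that plane, so the vertical stress must oscillate horizontally. This forces a dissipation that is superlinear in the released potential energy. Monotonicity of the potential energy was used to prove infinite time growth in \cite{KY,GGHSY}, and superlinear energy inequalities are a classical route to blow-up \cite{Lev}.

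Section~\ref{sec3} gives examples. In Section~\ref{sec4} we prove Theorem~\ref{thmB}. The strategy is to show that no limit state is compatible with the initial energy. It was used for curve flows by K.-S.~Chou \cite{Chou}, see also \cite{EI,MB}. In our problem smooth convergence is not available, since drops may hang from the layer by arbitrarily thin necks. The main work is to estimate the energy of these drops.

\section{Breakdown in finite time without surface tension}\label{sec2}

\begin{notations}
We write $\langle f\rangle(y)$ for the average of $f(\cdot,y)$ over $\T$. For a measurable set $\Omega\subset\T\times(0,\infty)$ with indicator function $\chi$ and $\int_\Omega y<\infty$ we put
\[
 A=\langle\chi\rangle,\qquad W(y)=\int_y^\infty A,\qquad M=\int_0^\infty A(1-A).
\]
Thus $W(y)$ is the weight below depth $y$, and $W(0)=H$.
\end{notations}

\begin{definition}
A \emph{layer} is a bounded domain in $\T\times(0,\infty)$ whose boundary consists of $\Sigma$ and a smooth closed embedded hypersurface $\Gamma$ disjoint from $\Sigma$. A \emph{smooth solution} is a smooth family of layers together with $u$ and $p$, smooth up to the boundary, that satisfy \eqref{flow} and one of the two conditions on $\Sigma$.
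\end{definition}

All our statements are a priori statements about a given solution. No existence theory is used.

\begin{lemma}\label{energy}
Along a smooth solution with $\gamma\geq0$ the volume is constant, and
\[
 \frac{d}{dt}\Big(\int_{\Omega_t}y-\gamma|\Gamma_t|\Big)=\frac12\int_{\Omega_t}|\tau|^2 .
\]
\end{lemma}

\begin{proof}
Since $\Div u=0$ and $u_d=0$ on $\Sigma$, the volume is constant and $\frac d{dt}\int y=\int u_d$. We multiply $\Div S=-e_d$ by $u$ and integrate by parts. The term on $\Sigma$ vanishes, so
\[
 \int_{\Omega_t}u_d=\frac12\int_{\Omega_t}|\tau|^2-\gamma\int_{\Gamma_t}\vec\kappa\cdot u
 =\frac12\int_{\Omega_t}|\tau|^2+\gamma\frac d{dt}|\Gamma_t|.\qedhere
\]
\end{proof}

\begin{definition}\label{defweak}
A \emph{supporting stress} for $\Omega$ is a symmetric matrix field $S\in L^2(\T\times(0,\infty))$ that vanishes outside $\Omega$ and satisfies $\Div S=-\chi e_d$ in the sense of distributions on $\T\times(0,\infty)$. Its \emph{dissipation} is $D=\frac12\int_0^\infty\langle|\tau|^2\rangle\,dy$, where $\tau$ is the trace-free part of $S$.

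A \emph{weak solution} is a family of measurable sets $\Omega_t$, $t\in[0,T)$, of equal volume and with $\int_{\Omega_t}y<\infty$, which has the following property. For almost every $t$ there is a supporting stress for $\Omega_t$, its dissipation $D(t)$ is measurable in $t$, and
\begin{equation}\label{enineq}
 \frac{a(t)^2}2\geq\frac{a_0^2}2+\int_0^tD\qquad\text{for almost every }t\in(0,T).
\end{equation}
\end{definition}

For $\gamma=0$ every smooth solution is a weak solution. Indeed, $S\nu=0$ on $\Gamma_t$ allows us to extend $S$ by zero, and Lemma~\ref{energy} gives equality in \eqref{enineq}.

\begin{lemma}\label{ampl}
We have $\frac12a^2=\int_0^\infty(1-A)W$ and $M\leq\min\{a,H\}$. If $a=0$, then $\Omega$ is flat up to a null set.
\end{lemma}

\begin{proof}
From $\int W=\int yA$ and $\int AW=\frac12H^2$ we get
\[
 \frac{a^2}2=\int_0^\infty(1-A)W=\iint_{y<y'}\big(1-A(y)\big)A(y')\,dy\,dy'.
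\]
The double integral vanishes only if $A$ is the indicator function of $(0,H)$. Multiplying its integrand by $A(y)(1-A(y'))\leq1$ turns it into $\frac12M^2$, so $M\leq a$. Finally, $M\leq\int A=H$.
\end{proof}

The next lemma estimates the pressure by the viscous stress, in the spirit of Ne\v cas' inequality \cite{Nec}. We apply it in the whole half cylinder, so the constants do not depend on the shape of $\Omega$.

\begin{lemma}\label{variance}
Every supporting stress satisfies $\langle S_{dd}\rangle=W$ and
\[
 \int_0^\infty\big\langle(S_{dd}-W)^2\big\rangle\,dy\leq12D+2\ell\sqrt{DM}.
\]
\end{lemma}

\begin{proof}
Averaging the last component of $\Div S=-\chi e_d$ gives $\langle S_{dd}\rangle'=-A$. As $\langle S_{dd}\rangle\in L^2$, it equals $W$.

Fix $k\in\frac{2\pi}\ell\Z^{d-1}\setminus\{0\}$ and let $n=(k/|k|,0)$. A hat denotes the $k$-th Fourier coefficient in $x$, and $\|\cdot\|$ is the norm of $L^2(0,\infty)$. Put
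\[
 q=\hat S_{dd},\qquad g=n\cdot\hat Se_d,\qquad f=n\cdot\hat Sn-\hat S_{dd}.
\]
The functions $f$ and $g$ depend only on $\tau$, and $\frac12|f|^2+2|g|^2\leq|\hat\tau|^2$. The force balance reads
\[
 g'=-i|k|(q+f),\qquad q'=-i|k|g-\hat\chi .
\]
Hence $g,q\in H^1(0,\infty)$, and
\[
 X:=\frac{\|g\|\|q'\|}{|k|}\leq\|g\|^2+\frac\ell{2\pi}\|g\|\|\hat\chi\|.
\]
We multiply the first equation by $\bar q$ and integrate by parts. This gives
\[
 \|q\|^2\leq X+\frac{|g(0)||q(0)|}{|k|}+\|f\|\|q\|.
\]
From $|g(0)|^2\leq2\|g\|\|g'\|$ and the same inequality for $q$ we obtain
\[
 \frac{|g(0)||q(0)|}{|k|}\leq2\sqrt{X\|q\|(\|q\|+\|f\|)}\leq\sqrt X\,(2\|q\|+\|f\|).
\]
With $N=\sqrt X+\frac12\|f\|$ it follows that $\|q\|^2\leq N^2+2N\|q\|$. Thus $\|q\|\leq(1+\sqrt2)N$, and
\[
 \|q\|^2\leq12X+3\|f\|^2\leq6\|\hat\tau\|^2+\sqrt2\,\ell\,\|\hat\tau\|\|\hat\chi\|.
\]
By Parseval's identity, $\sum_{k\neq0}\|\hat\tau\|^2\leq2D$ and $\sum_{k\neq0}\|\hat\chi\|^2=M$. Summation over $k\neq0$ proves the lemma.
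\end{proof}

\begin{proposition}\label{dissip}
If $a>0$, then every supporting stress satisfies
\[
 \Big(\frac{96M}{a^4}+\frac{64\,\ell^2M^3}{a^8}\Big)D\geq1 .
\]
\end{proposition}

\begin{proof}
Since $S_{dd}$ vanishes outside $\Omega$, the Cauchy--Schwarz inequality gives $W^2\leq A\langle S_{dd}^2\rangle$ for almost every $y$. Equivalently,
\[
 (1-A)W^2\leq A\big\langle(S_{dd}-W)^2\big\rangle .
\]
We multiply by $1-A$, take square roots and integrate. Lemmas~\ref{ampl} and~\ref{variance} yield
\[
 \frac{a^4}4\leq12MD+2\ell M^{3/2}D^{1/2}\leq12MD+\frac{a^4}8+\frac{8\ell^2M^3D}{a^4}.\qedhere
\]
\end{proof}

We can now prove Theorem~\ref{thmA} in a slightly more precise form.

\begin{theorem}\label{lifespan}
Every weak solution with $a_0>0$ satisfies, with $z_0=a_0^2/(2H)$,
\[
 T\leq\min\Big\{\frac{96}{a_0}+\frac{64\,\ell^2}{3a_0^3},\ \ \frac{24}{z_0}+\frac{4\ell^2}{3z_0^3}\Big\}.
\]
\end{theorem}

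\begin{proof}
Let $r(t)=\big(a_0^2+2\int_0^tD\big)^{1/2}$. By \eqref{enineq} this function is finite and locally absolutely continuous on $[0,T)$. Almost everywhere we have $r\leq a$ and $rr'=D$. The function
\[
 \Phi(r)=96\min\{r,H\}\,r^{-4}+64\,\ell^2\min\{r,H\}^3r^{-8}
\]
is decreasing. So Proposition~\ref{dissip} and Lemma~\ref{ampl} give $\Phi(r)rr'\geq1$, and therefore $T\leq\int_{a_0}^\infty\Phi(r)r\,dr$. Estimating the minimum by $r$ gives the first bound, and estimating it by $H$ gives the second.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{corrate}]
We have $z=a^2/(2H)$. If $z(t)\geq\ell$, then Theorem~\ref{lifespan} with initial time $t$ gives $T-t\leq(24+\frac43)/z(t)$.
\end{proof}

\section{Examples}\label{sec3}

\subsection*{Example One}
Let $\gamma=0$ and let $\Gamma_0$ be the graph $y=H+f(x)$ of any smooth $f\not\equiv0$ with mean zero and $f>-H$. Theorem~\ref{thmA} applies with $a_0^2=\langle f^2\rangle$. The bound depends neither on $H$ nor on the derivatives of $f$. In particular it is uniform for rapidly oscillating data, although the linear growth rate tends to zero at high frequencies.

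\subsection*{Example Two}
Let $d=2$, $H\geq2\sqrt\gamma>0$ and $\ell\geq2\pi\sqrt\gamma$. Take $f$ as before, containing only wave numbers $|k|\leq\gamma^{-1/2}$. For instance, $f=\varepsilon\cos(2\pi x/\ell)$ with any $\varepsilon\in(0,H)$. Then
\[
 2\gamma(L_0-\ell)\leq\gamma\int_\T f'^2\leq\int_\T f^2=\ell a_0^2,
\]
and Case i) of Theorem~\ref{thmB} applies. So every non-zero superposition of unstable modes has a finite lifespan, however small it is.

\subsection*{Example Three}
Case ii) also covers thin layers, as long as $\ell H>2\gamma$. Take a drop of fixed shape and area $\mu\in(2\gamma,\ell H)$ and place it at depth $R$. Join it by a very thin vertical filament to a film on the ceiling that holds the remaining liquid. Then $\frac\ell2a_0^2\geq\mu R-O(1)$ and $L_0=2R+O(1)$. Hence ii) holds for large $R$.

\subsection*{Example Four}
Let $\theta(s)$ be a small periodic solution of the pendulum equation $\gamma\theta''=-\sin\theta$. Define a periodic curve by $x'=\cos\theta$ and $y=H-\gamma\theta'$, so that $y'=\sin\theta$. With $u=0$ and $p=y-H$ it is a non-flat stationary solution of mean thickness $H$. Over one period,
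\[
 \ell a^2=\int(y-H)^2\cos\theta\,ds=-\gamma\int(y-H)(\sin\theta)'\,ds=\gamma\int\sin^2\theta\,ds.
\]
Thus $2\gamma(L-\ell)/(\ell a^2)=\int2(1-\cos\theta)\,ds\big/\int\sin^2\theta\,ds$, which tends to $1$ with the amplitude of $\theta$ tending to zero. Consequently the factor $2\gamma$ in Case i) cannot be replaced by a smaller one.

\section{The planar layer with surface tension}\label{sec4}

In this section $d=2$. Measuring lengths in units of $\sqrt\gamma$ and time in units of $1/\sqrt\gamma$, we may assume $\gamma=1$.

\begin{notations}
A \emph{state} is a layer $\Omega$ with connected $\Gamma$ together with a smooth symmetric field $S$ on $\overline\Omega$ such that $\Div S=-e_2$ in $\Omega$ and $S\nu=\vec\kappa$ on $\Gamma$. Again $\tau$ is the trace-free part of $S$. The domain $\Omega$ is an annulus. We parametrize $\Gamma$ by arclength such that $\int_\Gamma dx=\ell$. Its tangent is $\mathbf t=(\cos\theta,\sin\theta)$, so $\nu=(-\sin\theta,\cos\theta)$ and $\vec\kappa=\partial_s\mathbf t$. Green's formula reads
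\[
 \int_\Omega(\partial_yf-\partial_xg)=\int_\Gamma(f\,dx+g\,dy)-\int_\Sigma f\,dx.
\]
For $\beta\subset\Gamma$ let $L(\beta)$ be the length and $Q(\beta)=\int_\beta\cos^2\theta\,ds$. We put $h=y-H$ and $m=\min_\Gamma y\leq H$. Then $\int_\Gamma h\,dx=0$ and $\int_\Gamma h^2dx=\ell a^2$. The energy lies below that of the flat layer by the amount
\[
 F=\frac12\int_\Gamma h^2\,dx-L(\Gamma)+\ell .
\]
\end{notations}

By Lemma~\ref{energy} we have $F'=\frac12\|\tau\|_{L^2}^2$ along a solution. So we need lower bounds for $\|\tau\|_{L^2}$ when $F>0$. We start with the classical stress potential of plane elasticity.

\begin{lemma}\label{potential}
For every state there is a smooth map $\Psi:\overline\Omega\to\R^2$ with
\begin{equation}\label{symgrad}
 \partial_x\Psi_1=-\partial_y\Psi_2=\tau_{12},\qquad\partial_y\Psi_1+\partial_x\Psi_2=\tau_{22}-\tau_{11},
\end{equation}
whose values on $\Gamma$ are
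\begin{equation}\label{bdry}
 \Psi_1=\cos\theta-\tfrac12h^2+c,\qquad\Psi_2=\sin\theta-\sigma .
\end{equation}
Here $c$ is a constant and $\sigma:\Gamma\to\R$ satisfies $d\sigma=-h\,dx$. Any constant vector may be added to $\Psi$. Along $\Gamma$ the form $\omega=\Psi_1dx-\Psi_2dy$ equals
\begin{equation}\label{omega}
 \omega=(2\cos^2\theta-1)\,ds+\big(\tfrac12h^2+c\big)dx+d(\sigma h).
\end{equation}
Furthermore,
\begin{equation}\label{Fformula}
 2F=\int_\Gamma\big(\sigma\sin\theta-2+2\cos\theta\big)\,ds .
\end{equation}
\end{lemma}

\begin{proof}
The field $\tilde S=S+h\,\mathrm{Id}$ is divergence free. Hence the vector valued form $\tilde Se_2\,dx-\tilde Se_1\,dy$ is closed. Along $\Gamma$ it equals $\tilde S\nu\,ds=d\mathbf t+(-h\,dh,\,h\,dx)$, so its period vanishes. A primitive $\Psi$ satisfies \eqref{symgrad} and \eqref{bdry}. The last two formulas follow from $\sigma\,dh=d(\sigma h)+h^2dx$.
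\end{proof}

\begin{lemma}\label{cut}
Let $b>m$ be a regular value of $y|_\Gamma$, and let $U$ be a union of components of $\Omega\cap\{y>b\}$. Put $\beta=\Gamma\cap\partial U$ and $J=\partial U\cap\{y=b\}$. Then
\[
 \Big|\int_U(y-b)-L(\beta)+2Q(\beta)\Big|\leq|J|\Big(1+\int_J|\tau|\,dx\Big)+2\int_U|\tau|.
\]
\end{lemma}

\begin{proof}
Let $h_b=b-H$. All endpoints of $\beta$ lie at depth $b$, so $\int_\beta d(\sigma h)=-h_b\int_\beta h\,dx$. Also $\int_\beta dx=|J|$ and $\frac12\int_\beta(y-b)^2dx=\int_U(y-b)$. Therefore Green's formula for $\omega$ on $U$ and \eqref{omega} give
\[
 \int_U(y-b)-L(\beta)+2Q(\beta)=\int_J\big(\Psi_1+\tfrac12h_b^2-c\big)dx+\int_U(\tau_{22}-\tau_{11}).
\]
As $b>m$, the set $J$ consists of segments with endpoints on $\Gamma$. The first integrand on the right equals $\cos\theta$ at these endpoints, and its derivative is $\tau_{12}$.
\end{proof}

\begin{corollary}\label{rough}
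For every state and every $\eta>0$,
\[
 F+\frac\ell2(H-m)^2\leq2\ell+\eta\ell H+\Big(2+\frac\ell\eta\Big)\|\tau\|_{L^1}.
\]
\end{corollary}

\begin{proof}
Choose a regular value $b\in(m,m+\eta)$ such that the integral of $|\tau|$ over $\Omega\cap\{y=b\}$ is at most $\|\tau\|_{L^1}/\eta$. Apply Lemma~\ref{cut} to $U=\Omega\cap\{y>b\}$, and use $L(\beta)\leq L(\Gamma)$ together with
\[
 \int_U(y-b)+\eta\ell H\geq\int_\Omega(y-m)_+=\frac12\int_\Gamma h^2dx+\frac\ell2(H-m)^2.\qedhere
\]
\end{proof}

This suffices for Case ii) of Theorem~\ref{thmB}. For Case i) we need an isoperimetric inequality for hanging drops. As before, ``down'' is the direction of increasing $y$.

\begin{lemma}\label{drop}
Let $U\subset\R^2$ be bounded and open with area $\mu>0$. Let $\beta$ be a finite union of disjoint compact smooth arcs that meets every downward vertical ray starting in $U$. Suppose that a deepest point of $\beta$ lies on an arc with endpoints at depths $y_1$ and $y_2$. Then
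\[
 L(\beta)\geq\frac2\mu\int_U\Big(y-\frac{y_1+y_2}2\Big)+\frac65\sqrt\mu .
\]
\end{lemma}

\begin{proof}
Let $b=\max_\beta y$, and let $\mu\,w(y)$ be the area of the part of $U$ below depth $y$. Then $w(b)=0$, and $-\mu w'$ is the length of the horizontal slice of $U$. Let $\Lambda\in(0,\infty)$ be the essential supremum of $-\mu w'$ on the half line $\{w\leq\frac45\}$. With $\alpha=\max\{w,\frac45\}$ we have $ds\geq\alpha|dy|+\sqrt{1-\alpha^2}\,|dx|$. By the assumption on rays, the part of $\beta$ in $\{w\leq\frac45\}$ has a horizontal projection of measure at least $\Lambda$. Thus
\[
 L(\beta)\geq\int_{y_1}^b\alpha\,dy+\int_{y_2}^b\alpha\,dy+\frac35\Lambda .
\]
For $j=1,2$ we have $\frac1\mu\int_U(y-y_j)=\int_{y_j}^bw-\int_{-\infty}^{y_j}(1-w)$. Hence
\[
 \int_{y_j}^b\alpha\,dy-\frac1\mu\int_U(y-y_j)\geq\int_{-\infty}^b\big(\tfrac45-w\big)_+dy\geq\frac\mu\Lambda\int_0^{4/5}\big(\tfrac45-w\big)dw=\frac{8\mu}{25\Lambda}.
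\]
Finally, $\frac{16\mu}{25\Lambda}+\frac35\Lambda\geq2\sqrt{48\mu/125}\geq\frac65\sqrt\mu$.
\end{proof}

The following proposition excludes all approximate equilibria below the energy of the flat layer.

\begin{proposition}\label{gap}
Let $\ell>0$, $H\geq2$ and $\delta>0$. There is $\varepsilon_0>0$ such that every state with $F\geq\delta$ satisfies $\|\tau\|_{L^2}\geq\varepsilon_0$.
\end{proposition}

\begin{proof}
Suppose there is a sequence of states with $F\geq\delta$ and $\|\tau\|_{L^2}\to0$. Then also $\|\tau\|_{L^1}\to0$. We suppress the index and discard finitely many terms when necessary. The symbol $o(1)$ refers to this sequence, and $C$ depends only on $\ell$ and $H$.

\medskip\noindent\emph{Step 1: Normalization of $\Psi$.}
Corollary~\ref{rough} gives $(H-m)^2\leq4-2\delta/\ell+o(1)$. As $H\geq2$, all layers contain a fixed strip $B=\T\times(0,m_0)$. The only periodic infinitesimal rigid motions are constants. So Korn's inequality \cite{DL} on $B$ states that
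\[
 \min_{v\in\R^2}\|\Psi-v\|_{H^1(B)}\leq C_B\|\nabla\Psi+\nabla\Psi^T\|_{L^2(B)}.
\]
By \eqref{symgrad} and the trace theorem we can normalize $\Psi$ such that $\int_\Sigma|\Psi|\,dx=o(1)$. Green's formula then gives $\int_\Gamma\omega=o(1)$. By \eqref{omega} this means $F+2Q(\Gamma)=(1-c)\ell+o(1)$. Hence $c\leq1$.

\medskip\noindent\emph{Step 2: The length near the ceiling.}
Let $R\geq H$. Choose a regular value $b\in(R,R+1)$ such that the integral of $|\tau|$ over $\Omega\cap\{y=b\}$ is at most one. Lemma~\ref{cut} gives $L(\Gamma\cap\{y>b\})\geq\int_\Omega(y-b)_+-C$. On the other hand, $F>0$ implies $L(\Gamma)\leq\int_\Omega y+\ell$. Subtracting, we find
\begin{equation}\label{length}
 L(\Gamma\cap\{y\leq R\})\leq CR .
\end{equation}

\medskip\noindent\emph{Step 3: Good points.}
For $K\geq H^2$ consider the $K$-Lipschitz function
\[
 g(x)=\min\{y'+K\operatorname{dist}(x,x'):(x',y')\in\Gamma\}.
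\]
The set $G=\{0<y<g(x)\}$ is contained in $\Omega$. Let $Z$ be the compact set of all $x$ with $(x,g(x))\in\Gamma$. Outside $Z$ the minimum is attained at some $x'\neq x$, so $|g'|=K$ almost everywhere there.

Let $b$ be a regular value of $y|_\Gamma$. Each component of $\Gamma\cap\{y<b\}$ contributes a connected set to $\{g<b\}$, and this set is $\T$ if the component is all of $\Gamma$. So $\{g<b\}$ has at most $\#(\Gamma\cap\{y=b\})$ boundary points. The coarea formula and \eqref{length} yield $\int_{\{g<R\}}|g'|\leq CR$. Moreover, $|\{g\geq R\}|\leq\ell H/R$. Taking $R=\sqrt K$ we obtain $|\T\setminus Z|\leq C/\sqrt K$.

Let $e=(\pm\frac1{2K},1)$. The segments parallel to $e$ from the graph of $g$ to $\Sigma$ foliate $G$. Their foot points $x\mp g(x)/(2K)$ have derivative in $[\frac12,\frac32]$. By \eqref{symgrad}, the derivative of $\Psi\cdot e$ along these segments is bounded by $C|\tau|$. Using both signs, we get
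\[
 \int_{\operatorname{graph}g}|\Psi|\,ds\leq C_K\Big(\int_\Sigma|\Psi|\,dx+\|\tau\|_{L^1}\Big).
\]
We now let $K\to\infty$ along the sequence so slowly that
\[
 \varepsilon^2:=\int_{\operatorname{graph}g}|\Psi|\,ds=o(1).
\]
The compact set $Z'=\{x\in Z:|\Psi(x,g(x))|\leq\varepsilon\}$ then satisfies $|\T\setminus Z'|=o(1)$. Let $\Gamma'\subset\Gamma$ be the graph of $g$ over $Z'$. We call its points \emph{good}. Put $\phi(r)=\sqrt{1+r}+\sqrt{1-r}$, so that $\phi(\sin\theta)^2=2+2|\cos\theta|$. By \eqref{bdry} and $c\leq1$, every good point satisfies
\begin{equation}\label{good}
 \sigma=\sin\theta+o(1),\qquad|h|\leq\phi(\sin\theta)+o(1)\leq3 .
\end{equation}
The existence of a good point also shows $c\geq-2$.

\medskip\noindent\emph{Step 4: Splitting the energy.}
The vertical segments from $\Sigma$ to the good points are disjoint crosscuts of the annulus $\Omega$. Hence the good points have the same cyclic order on $\Gamma$ as their abscissae on $\T$. Each component $I_i$ of $\T\setminus Z'$ therefore corresponds to a component $\beta_i$ of $\Gamma\setminus\Gamma'$, and conversely. Together with $I_i\times\{0\}$ and two vertical segments, $\beta_i$ bounds a disc $\Omega_i\subset\Omega$. These discs are disjoint, and we lift them to $\R^2$. Put
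\[
 \lambda_i=|I_i|,\quad\mu_i=|\Omega_i|,\quad\rho_i=\int_{\beta_i}\omega,\quad
 Y_i=\int_{\beta_i}(\sigma\sin\theta-2+2\cos\theta)\,ds.
\]
We know that $\sum\lambda_i=o(1)$. Subtracting Green's formulas for $\omega$ on $\Omega_i$ and on $G\cap\{x\in I_i\}$ gives $\sum|\rho_i|\leq\varepsilon^2+2\|\tau\|_{L^1}=o(1)$. By \eqref{bdry}, the integrand of \eqref{Fformula} is at most $-(1-\cos\theta)^2+|\Psi|$. Using this on $\Gamma'$, we get $2F\leq\varepsilon^2+\sum Y_i$. So we reach a contradiction once we have shown that
\begin{equation}\label{claim}
 Y_i\leq2|\rho_i|+C\lambda_i\qquad\text{for all }i.
\end{equation}

\medskip\noindent\emph{Step 5: Proof of \eqref{claim}.}
Fix $i$, write $L=L(\beta_i)$, and drop the index from $\lambda_i,\mu_i,\rho_i,Y_i$. All terms $o(1)$ below are uniform in $i$. Subscripts $1$ and $2$ refer to the initial and the final point of $\beta_i$, and $\bar h,\bar\sigma$ are the means of the two values. Green's formula on $\Omega_i$ gives
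\[
 \sigma_1-\sigma_2=\mu-H\lambda,\qquad\int_{\beta_i}h^2dx=2\int_{\Omega_i}h+H^2\lambda.
\]
In particular $\sigma_2h_2-\sigma_1h_1=\bar\sigma(h_2-h_1)-\mu\bar h+O(\lambda)$. We insert this into
\[
 Y=\sigma_2h_2-\sigma_1h_1+\int_{\beta_i}h^2dx-2L+2\lambda.
\]
Directly, and with the help of \eqref{omega}, we obtain the two expressions
\begin{align}
 Y&=2\int_{\Omega_i}(h-\bar h)-2L+\mu\bar h+\bar\sigma(h_2-h_1)+O(\lambda),\label{Y1}\\
 Y&=2\rho-4Q(\beta_i)+\mu\bar h-\bar\sigma(h_2-h_1)+O(\lambda).\label{Y2}
\end{align}
By \eqref{good} we have $\sin\theta_1-\sin\theta_2=\mu+o(1)$ and $|h_2-h_1|\leq\min\{L,6\}$. As $\phi$ is even and concave, it follows that
\begin{equation}\label{ends}
 \mu\leq2+o(1),\quad|\bar\sigma|\leq1-\frac\mu2+o(1),\quad\bar h\leq\phi\big(\min\{\tfrac\mu2,1\}\big)+o(1).
\end{equation}
Every downward ray from $\Omega_i$ meets $\overline{\beta_i}$. If $\mu\leq2$, then Lemma~\ref{drop}, \eqref{Y1} and \eqref{ends} give
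\begin{equation}\label{Y3}
 Y\leq\mu\bar h-\Big(1-\frac\mu2\Big)L-\frac65\mu^{3/2}+o(1)\min\{L,6\}+C\lambda .
\end{equation}
The signed area between an arc of length $L$ and its chord is at most $L^2/(2\pi)$. This follows from the isoperimetric inequality after reflection at the midpoint of the chord. Thus $\mu\leq L^2/(2\pi)+C\lambda$. We distinguish three cases.

\smallskip
\emph{Case 1: $\mu\leq\frac14$.} Then $\mu\leq\min\{\frac14,\frac{L^2}{2\pi}\}+C\lambda\leq\frac L5+C\lambda$. Since $\bar h\leq3$, inequality \eqref{Y3} gives $Y\leq(\frac35-\frac78+o(1))L+C\lambda\leq C\lambda$.

\smallskip
\emph{Case 2: $\frac14<\mu\leq2$.} Then $L\geq\sqrt{2\pi\mu}-o(1)$. With $r=\mu/2$ we have
\[
 \mu\,\phi(r)^2=4r\big(1+\sqrt{1-r^2}\big)\leq3\sqrt3<\big(\tfrac{23}{10}\big)^2.
\]
Because $\sqrt{2\pi}>\frac{12}5$, we conclude from \eqref{ends} and \eqref{Y3} that
\[
 Y\leq\sqrt\mu\,\Big(\frac{23}{10}-(1-r)\sqrt{2\pi}-\frac{12}5r\Big)+o(1)\leq-\frac1{20}+o(1)<0 .
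\]

\smallskip
\emph{Case 3: $\mu>2$.} Now \eqref{ends} gives $\mu=2+o(1)$, $\bar\sigma=o(1)$ and $\mu\bar h\leq2\sqrt2+o(1)$. Choose $b_0$ such that $U_0=\Omega_i\cap\{y>b_0\}$ has area $2$. Then $|\Omega_i\setminus U_0|=o(1)$.

If $b_0\leq H+4$, then Lemma~\ref{drop} for $U_0$ gives $\int_{\Omega_i}(h-\bar h)\leq L-\frac65\sqrt2+o(1)$. By \eqref{Y1} we get $Y\leq-\frac25\sqrt2+o(1)<0$.

If $b_0>H+4$, we choose a regular value $b\in(b_0-1,b_0)$ such that the slice $J=\Omega_i\cap\{y=b\}$ satisfies $|J|+\int_J|\tau|\,dx=o(1)$. The two vertical segments end above depth $b$. So $U=\Omega_i\cap\{y>b\}$ is a union of components of $\Omega\cap\{y>b\}$, and $\beta=\Gamma\cap\partial U$ is part of $\beta_i$. We apply Lemma~\ref{cut} to $U$, and then Lemma~\ref{drop} to $U_0$ and $\beta$:
\[
 2Q(\beta_i)\geq2Q(\beta)\geq L(\beta)-\int_{U_0}(y-b)-o(1)\geq\frac65\sqrt2-o(1).
\]
Hence \eqref{Y2} gives $Y\leq2\rho-\frac25\sqrt2+o(1)\leq2|\rho|$.

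This proves \eqref{claim} and the proposition.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmB}]
In Case ii) we have $F(0)>2\ell$. Fix $\eta>0$ with $F_*:=2\ell+\eta\ell H<F(0)$. The function $F$ is nondecreasing. Corollary~\ref{rough} and $\|\tau\|_{L^1}^2\leq\ell H\|\tau\|_{L^2}^2$ give
\[
 F'=\frac12\|\tau\|_{L^2}^2\geq\frac{(F-F_*)^2}{2\ell H(2+\ell/\eta)^2}.
\]
Therefore $T\leq2\ell H(2+\ell/\eta)^2/(F(0)-F_*)$.

In Case i) we have $F(0)\geq0$. Suppose that $\tau\equiv0$ at time zero. Then $\Psi$ is constant by \eqref{symgrad} and periodicity, and we may take $\Psi=0$. Formula \eqref{Fformula} becomes $2F(0)=-\int_{\Gamma_0}(1-\cos\theta)^2ds$. This is negative because $\Omega_0$ is not flat, a contradiction. Hence $F'(0)>0$, and $\delta:=F(t_0)>0$ for small $t_0>0$. By Proposition~\ref{gap}, $F'\geq\frac12\varepsilon_0^2$ on $[t_0,T)$. If $T$ were infinite, $F$ would eventually exceed $2\ell$, and Case ii) would apply from that time on. Thus $T<\infty$.
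\end{proof}

\end{document}
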